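\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{exm}{Example}[section]
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\rr}{\mathbb R}
\newcommand{\rt}{\mathbb T}
\newcommand{\al}{\alpha}
\newcommand{\bet}{\beta}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\,\mathrm d}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\scrE}{\mathscr E}
\newcommand{\bM}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title[Connectivity and the $H$-theorem]{Connectivity and the $H$-theorem:\\ a rate of equilibration for renormalized solutions of the Boltzmann equation}
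\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the large-time behavior of the cutoff Boltzmann equation on the torus, for a single gas or a mixture. The renormalized solutions of DiPerna and Lions are known to approach the family of global Maxwellians, by a compactness argument which gives no rate. We prove a rate which depends on the solution only through its mass, energy and entropy. The total time spent at distance more than $\eps$ from the Maxwellians is at most $C\eps^{-p}$ in the metric of convergence in measure, and at most $e^{C/\eps}$ in $L^1$. For mixtures it suffices that the species form a \emph{connected graph} of collisions, and no species has to collide with itself. The proof transfers to collisions a principle found by He and Tadmor in alignment dynamics: interactions across a connected graph control self-interactions. This yields a stability theorem for Maxwell's law which needs neither moments nor regularity.
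\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Boltzmann dynamics of gas mixtures --- statement of main results}

\subsection{The kinetic description of mixtures}
We consider finitely many gases in the periodic box $\rt^d=\rr^d/\mathbb Z^d$, $d\geq2$. Species $\al\in\cI$ has molecular mass $m_\al>0$, and its distribution $f_\al(t,x,v)\geq0$ is governed by
\begin{equation}\label{eq:B}
\partial_tf_\al+v\cdot\nabla_xf_\al=Q_\al(f):=\sum_{\bet\in\cI}\int_{\rr^d}\int_{\mathbb S^{d-1}}B_{\al\bet}\big(f_\al'f'_{\bet*}-f_\al f_{\bet*}\big)\D\sigma\D v_*.
\end{equation}
Here $f_{\bet*}=f_\bet(v_*)$, $f_\al'=f_\al(v')$ and $f_{\bet*}'=f_\bet(v_*')$. In the variables
\begin{equation}\label{eq:Uz}
U=\frac{m_\al v+m_\bet v_*}{m_\al+m_\bet},\qquad z=v-v_*,\qquad \D v\D v_*=\D U\D z,
\end{equation}
the collision $(v,v_*)\mapsto(v',v_*')$ keeps $U$ and replaces $z$ by $|z|\sigma$. The kernels are hard or soft, with angular cutoff:
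\begin{equation}\label{eq:kernel}
B_{\al\bet}=|z|^\gamma\, b_{\al\bet}\Big(\frac z{|z|}\cdot\sigma\Big),\quad -d<\gamma<2,\quad b_{\al\bet}=b_{\bet\al}\geq0,\quad a_{\al\bet}:=\int b_{\al\bet}\D\sigma<\infty.
\end{equation}
The case of one species is the classical Boltzmann equation. Hard spheres correspond to $d=3$, $\gamma=1$ and constant $b_{\al\bet}$.

The array $A=\{a_{\al\bet}\}$ defines the \emph{collision graph}, with an edge (or a loop) $\al\bet$ whenever $a_{\al\bet}>0$. We assume throughout that
\begin{equation}\label{eq:connected}
\text{the collision graph is connected, and } A\neq0.
\end{equation}
Let $M_{u,\theta}(v)=(2\pi\theta)^{-d/2}e^{-|v-u|^2/2\theta}$. An \emph{equilibrium} is a family of Maxwellians with a common velocity and temperature,
\[
\bM=\{\rho_\al M_{u,\theta/m_\al}\}_{\al\in\cI},\qquad \rho_\al,\theta>0,\quad u\in\rr^d .
\]
The entropy is produced at the rate $D(t)=\int\cD(f(t,x,\cdot))\D x$, where
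\begin{equation}\label{eq:D}
\begin{split}
\cD(F)&:=\frac14\sum_{\al,\bet}\iiint B_{\al\bet}\big(F_\al'F'_{\bet*}-F_\al F_{\bet*}\big)\log\frac{F_\al'F'_{\bet*}}{F_\al F_{\bet*}}\D\sigma\D v_*\D v\\
&\geq\sum_{\al,\bet}\iiint B_{\al\bet}\,q_{\al\bet}^2\D\sigma\D v_*\D v,\qquad q_{\al\bet}:=\Big|\sqrt{F_\al'F'_{\bet*}}-\sqrt{F_\al F_{\bet*}}\Big|.
\end{split}
\end{equation}

\subsection{Renormalized solutions must equilibrate}
For general large data, the global theory of the Boltzmann equation is that of DiPerna and Lions \cite{DL89,DL91}. We use the following properties of their \emph{renormalized solutions}, and take these properties as the definition in the case of mixtures. First, $f_\al\in C([0,\infty);L^1_+)$ and
\begin{equation}\label{eq:renorm}
(\partial_t+v\cdot\nabla_x)\Gamma(f_\al)=\Gamma'(f_\al)\,Q_\al(f)\quad\text{in distributions}
\end{equation}
for every $\Gamma\in C^1([0,\infty))$ with compactly supported derivative. Second, for some $C_0$ and all $t$ and $\al$,
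\begin{equation}\label{eq:bounds}
\iint f_\al\geq\frac1{C_0},\qquad \iint f_\al\big(1+|v|^2+|\log f_\al|\big)\leq C_0,\qquad\int_0^\infty D(t)\D t\leq C_0 .
\end{equation}
These bounds follow from conservation of mass and the energy and entropy inequalities, with $C_0$ determined by the initial mass, energy and entropy. According to the recent preprint \cite{OAI26}, renormalized solutions need not be unique. Our results apply to every one of them.

Recall what is known about their large-time behavior. Desvillettes \cite{Des90}, Arkeryd \cite{Ark92} and Lions \cite{Lio94} proved convergence to global Maxwellians along subsequences of times. These proofs rest on compactness and give no rate. Rates far from equilibrium go back to Desvillettes and Villani \cite{DV05}, who assume smoothness, moments and a Gaussian lower bound, all uniformly in time. Under a priori bounds of this type the rate was improved to an exponential one for hard spheres \cite{GMM17}. Without cutoff, the hypotheses were reduced to pointwise bounds on the hydrodynamic fields \cite{IS22}. Very recently, Lee \cite{Lee26} obtained constructive rates for classes of low-regularity solutions by means of a finite-time transport estimate. Mixtures were treated near equilibrium in \cite{DJMZ16,BD16}, where each species collides with itself. To our knowledge, it has remained open whether \emph{any} explicit rate holds for all renormalized solutions, even for a single gas of hard spheres.

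Our main result gives such a rate. We measure distances in two ways,
\[
\dist(f,g):=\sum_\al\iint\min\{|f_\al-g_\al|,1\}\D v\D x,\qquad \dist_1(f,g):=\sum_\al\|f_\al-g_\al\|_{L^1}.
\]
Here and below, $C$ and $c$ denote positive constants which depend only on $C_0$ and on the model, that is, on $d,\gamma,\{m_\al\},\{b_{\al\bet}\}$.

\begin{thm}[{\bf Rate of equilibration}]\label{thm:main}\mbox{}\newline
Assume \eqref{eq:kernel} and \eqref{eq:connected}. There exist $\kappa=\kappa(d)>0$ and $C$ with the following property. Let $\scrE$ be the set of equilibria with $\rho_\al,\theta\in[1/C,C]$ and $|u|\leq C$. Then every renormalized solution of \eqref{eq:B} with the bounds \eqref{eq:bounds} satisfies
\begin{equation}\label{eq:pointwise}
\dist(f(t),\scrE)\leq C\Big(\int_t^\infty D(s)\D s\Big)^{\kappa/2}\qquad\text{for all }t\geq0 .
\end{equation}
Moreover, for every $0<\eps<1$,
\begin{align}
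\meas\{t\geq0:\ \dist(f(t),\scrE)>\eps\}&\leq C\eps^{-3/\kappa},\label{eq:poly}\\
\meas\{t\geq0:\ \dist_1(f(t),\scrE)>\eps\}&\leq e^{C/\eps}.\label{eq:log}
\end{align}
In particular,
\begin{equation}\label{eq:cesaro}
\frac1T\int_0^T\dist_1(f(t),\scrE)\D t\leq\frac C{\log T},\qquad T\geq2 .
\end{equation}
\end{thm}

No regularity, higher moment, lower bound or local conservation law is assumed. The proof uses no compactness of solutions. Since the right side of \eqref{eq:pointwise} tends to zero, it also recovers the qualitative convergence to the family of Maxwellians.

\begin{rmk}[{\bf What is sharp, and what is not proved}]
The theorem bounds the distance to a \emph{family} of equilibria. The temperature cannot be replaced by the one dictated by the initial energy, see example \ref{ex:temp}. We do not prove that the temperature of the nearest equilibrium converges as $t\to\infty$. For soft potentials, the power law in \eqref{eq:poly} is optimal up to the value of the exponent, see example \ref{ex:soft}. We do not know whether the logarithm in \eqref{eq:cesaro} is sharp. It enters only through the mass which an $L\log L$ bound allows on a set of small measure. If $f$ happens to be bounded in $L^\infty_tL^q_{x,v}$ for some $q>1$, the same proof gives a power law in $L^1$.
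\end{rmk}

\begin{exm}[{\bf No self-collisions}]
Take two species with $b_{11}=b_{22}\equiv0$ and $b_{12}\not\equiv0$, or a longer chain in which each species collides only with its neighbors. Each gas on its own would stream freely, yet theorem \ref{thm:main} applies. Connectivity cannot be dropped, since two components of the graph may rest forever at different temperatures.
\end{exm}

\subsection{Stability of Maxwell's law}
Our starting point is the work of He and Tadmor \cite{HT21} on multi-species alignment. They showed that on a connected graph, the velocity fluctuations \emph{across} species dominate the fluctuations \emph{within} each species, so that self-interactions can be dispensed with. We prove the same principle for collisions, with fluctuations replaced by the failure of detailed balance.

Let $G_\al$ be probability densities on $\rr^d$, and write $P=G_\al\otimes G_\bet$ in the variables \eqref{eq:Uz}. The \emph{collision defect} of the pair is
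\begin{equation}\label{eq:defect}
\delta(\al,\bet):=\sup_{R\in O(d)}\iint|P(U,Rz)-P(U,z)|\D U\D z .
\end{equation}
We show that $\delta(\al,\bet)$ controls $\delta(\bet,\bet)$, and in fact controls the defect of a simultaneous collision among $N$ particles of species $\bet$, at a cost $CN^2$. For large $N$, such an invariance forces $G_\bet$ to be nearly Maxwellian. This many-particle step is the core of the argument for a single gas as well.

\begin{thm}[{\bf Stability of Maxwell's law}]\label{thm:stab}\mbox{}\newline
Assume \eqref{eq:connected}. Let $\eta>0$, and let $\{G_\al\}$ be arbitrary probability densities with $\delta(\al,\bet)\leq\eta$ on every edge of the collision graph. Then there exist $u\in\rr^d$ and $\theta>0$ such that
\[
\|G_\al-M_{u,\theta/m_\al}\|_{L^1}\leq C\eta^{1/6},\qquad\al\in\cI ,
\]
where $C$ depends only on $d$, $\{m_\al\}$ and $A$.
\end{thm}

The known lower bounds on the entropy production, e.g., \cite{CC92,Vil03}, control the stronger distance of relative entropy. For physical kernels they require information, such as moments, which \eqref{eq:bounds} does not supply at individual points $(t,x)$. The passage from binary collisions to the energy sphere is in the spirit of Kac \cite{Kac56}. The passage from the sphere to the Maxwellian uses the finite de Finetti theorem of Diaconis and Freedman \cite{DF87}.

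Section \ref{sec:cross} shows that cross-collisions control self-collisions. Section \ref{sec:stab} proves theorem \ref{thm:stab} and relates the defect to the entropy production. Section \ref{sec:stream} treats the transport, and section \ref{sec:proof} proves theorem \ref{thm:main}. The two examples are in section \ref{sec:ex}.

\section{Cross-collisions control self-collisions}\label{sec:cross}

Consider $n$ particles of species $\al_1,\dots,\al_n$, and equip $(\rr^d)^n$ with the inner product $\sum_im_{\al_i}v_i\cdot w_i$. An \emph{$n$-particle collision} is a linear isometry which fixes every vector $(u,\dots,u)$. These maps conserve momentum and energy. They form a group $\cO_n$, which is the orthogonal group of the zero-momentum subspace
\[
E_n=\Big\{w:\ \sum_im_{\al_i}w_i=0\Big\},\qquad\dim E_n=d(n-1).
\]
For $n=2$ they are the maps $(U,z)\mapsto(U,Rz)$ with $R\in O(d)$. We extend \eqref{eq:defect} by setting
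\[
\delta(\al_1,\dots,\al_n):=\sup_{g\in\cO_n}\|P\circ g-P\|_{L^1},\qquad P=G_{\al_1}\otimes\dots\otimes G_{\al_n}.
\]
A collision among some of the particles is also a collision among all of them, and the idle factors of $P$ integrate to one. Since collisions preserve Lebesgue measure,
\begin{equation}\label{eq:sub}
\|P\circ(g_1g_2)-P\|_{L^1}\leq\|P\circ g_1-P\|_{L^1}+\|P\circ g_2-P\|_{L^1}.
\end{equation}
Bounding a defect therefore amounts to writing collisions as short products of simpler ones. Let $s_w\in\cO_n$ be the reflection in the hyperplane $w^\perp$, for $0\neq w\in E_n$. Every element of $\cO_n$ is a product of at most $\dim E_n$ reflections, and
\begin{equation}\label{eq:conj}
s_w=g^{-1}s_{gw}\,g,\qquad g\in\cO_n .
\end{equation}

The first lemma is the counterpart of \cite[Lemma 3.2]{HT21}: two particles which never meet can be made to collide through a third one.

\begin{lem}[{\bf Collision through an intermediary}]\label{lem:three}
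For any three species, not necessarily distinct,
\[
\delta(\bet,\bet')\leq\delta(\al,\bet,\bet')\leq C\big(\delta(\al,\bet)+\delta(\al,\bet')\big).
\]
\end{lem}

\begin{proof}
The first inequality follows from the definition. For the second, label the particles $1,2,3$ and denote their masses by $\mu_1,\mu_2,\mu_3$. Call a collision of the pair $12$ or of the pair $13$ a \emph{move}. By \eqref{eq:sub}, it suffices to write every element of $\cO_3$ as a product of boundedly many moves.

We have $E_3=\rr^d\otimes W$, where $W=\{\xi\in\rr^3:\sum\mu_i\xi_i=0\}$ carries the inner product $\sum\mu_i\xi_i\xi_i'$. Let $e_1,e_2\in W$ be the unit vectors in the directions of
\[
(1/\mu_1,\,-1/\mu_2,\,0)\qquad\text{and}\qquad(1/\mu_1,\,0,\,-1/\mu_3).
\]
They are neither parallel nor orthogonal. The moves are precisely the isometries of one of the subspaces $\rr^d\otimes e_j$, extended by the identity on its orthogonal complement.

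Take $0\neq w=y_1\otimes e_1+y_2\otimes e_2\in E_3$. Choose a plane $\Pi\subset\rr^d$ containing $y_1$ and $y_2$, and identify $\Pi$ with $\mathbb C$. Then $w\in\Pi\otimes W\simeq\mathbb C^2$. Among the moves are those which rotate $\Pi\otimes e_j$. They act on $\mathbb C^2$ by multiplying the line $\mathbb Ce_j$ by a phase and fixing the line $\mathbb Ce_j^\perp$. On the projective line $\mathbb{CP}^1\simeq\mathbb S^2$ they act as the rotations about the axis with end points $[e_j]$ and $[e_j^\perp]$. The two axes are distinct, because $e_1,e_2$ are neither parallel nor orthogonal.

Every rotation of $\mathbb S^2$ is a product of at most $L$ rotations about two given distinct axes, where $L$ depends only on the angle between them \cite{Low71}. Hence a product $g$ of at most $L$ moves takes $[w]$ to $[e_1]$. Then $gw\in\rr^d\otimes e_1$, so $s_{gw}$ is itself a move. By \eqref{eq:conj}, $s_w$ is a product of at most $2L+1$ moves, and every element of $\cO_3$ is a product of at most $2d(2L+1)$ moves.
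\end{proof}

Next we pass from three particles to many. It is essential that the cost grows only polynomially.

\begin{lem}[{\bf Many-particle self-collisions}]\label{lem:many}
For any species $\al,\bet$, not necessarily distinct, and any $N\geq3$,
\[
\delta(\underbrace{\bet,\dots,\bet}_{N})\leq CN^2\,\delta(\al,\bet).
\]
\end{lem}

\begin{proof}
Applying lemma \ref{lem:three} twice gives $\delta(\bet,\bet,\bet)\leq C\delta(\bet,\bet)\leq C\delta(\al,\bet)$. It remains to write each element of $\cO_N$ as a product of at most $2dN^2$ three-particle collisions.

Let $w\in E_N$ have at least three non-zero entries. Since $\sum w_i=0$, we have $\sum_{i<j}w_i\cdot w_j<0$. Averaging over the triples of non-zero entries, we find one with
\[
w_i\cdot w_j+w_j\cdot w_k+w_k\cdot w_i\leq0 .
\]
Its sum $p=w_i+w_j+w_k$ and its energy $e=|w_i|^2+|w_j|^2+|w_k|^2$ then satisfy $|p|^2\leq e$. Choose $y\in\rr^d$ with $\frac12|p|^2+2|y|^2=e$. The triple $(0,\frac p2+y,\frac p2-y)$ has the same sum and energy, so it is the image of $(w_i,w_j,w_k)$ under a three-particle collision. This lowers the number of non-zero entries.

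Thus every $0\neq w\in E_N$ is taken to a vector with two non-zero entries by at most $N-2$ three-particle collisions. The reflection associated with such a vector is a two-particle collision. By \eqref{eq:conj}, $s_w$ is a product of at most $2N$ three-particle collisions. Since $\dim E_N\leq dN$, the claim follows.
\end{proof}

\section{Stability of Maxwell's law}\label{sec:stab}

We shall use two known results. The first is due to Diaconis and Freedman \cite[Theorem 1]{DF87}. If $\xi$ is uniformly distributed on the sphere of radius $\sqrt n$ in $\rr^n$ and $k\leq n-4$, then
\begin{equation}\label{eq:DF}
\big\|\mathrm{Law}(\xi_1,\dots,\xi_k)-\text{standard Gaussian}\big\|_{L^1}\leq\frac{2(k+3)}{n-k-3}.
\end{equation}
The second is the weighted Poincar\'e inequality \cite[Lemma 3.1]{HT21}. If $|\cI|\geq2$, then for all vectors $\{y_\al\}$,
\begin{equation}\label{eq:Poin}
\sum_{\al,\bet}a_{\al\bet}|y_\al-y_\bet|^2m_\al m_\bet\geq\frac{\lambda_2}{\sum_\al m_\al}\sum_{\al,\bet}|y_\al-y_\bet|^2m_\al m_\bet .
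\end{equation}
Here $\lambda_2$ is the second eigenvalue of the graph Laplacian of $A$ weighted by $\{m_\al\}$, which is positive by \eqref{eq:connected}. We also record the elementary bound
\begin{equation}\label{eq:gauss}
\|M_{u,\theta}-M_{u',\theta'}\|_{L^1}\leq C\Big(\frac{|u-u'|}{\sqrt\theta}+\Big|\log\frac{\theta'}{\theta}\Big|\Big).
\end{equation}

\begin{proof}[Proof of theorem \ref{thm:stab}]
We may assume that $\eta$ is small. The proof has three steps.

\medskip\noindent
{\bf Step \#1. A mixture of Maxwellians}. Fix a species $\bet$ and write $G=G_\bet$. By \eqref{eq:connected}, $\bet$ is an end point of an edge. Let $\overline P$ be the average of $G^{\otimes N}$ over the group $\cO_N$. Lemma \ref{lem:many} gives
\[
\|G^{\otimes N}-\overline P\|_{L^1}\leq CN^2\eta .
\]
Put $n=d(N-1)$, $u=\frac1N\sum v_i$ and $\theta=\frac1n\sum|v_i-u|^2$. Then $\theta>0$ almost surely. Let $\pi$ be the law of $(u,\theta)$. Under $\overline P$, and conditionally on $(u,\theta)$, the vector $(v_i-u)_{i\leq N}$ is uniformly distributed on the Euclidean sphere of radius $\sqrt{n\theta}$ in $E_N$.

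The pair $(v_1-u,v_2-u)$ is a linear function of $2d$ orthonormal coordinates of $E_N$. By \eqref{eq:DF}, its conditional law is within $C/N$ of the centered Gaussian with covariance $\theta(\delta_{ij}-\frac1N)\,\mathrm{Id}$, $i,j\in\{1,2\}$. This Gaussian is in turn within $C/N$ of $M_{0,\theta}\otimes M_{0,\theta}$. Taking two-particle marginals and choosing $N\approx\eta^{-1/3}$, we obtain
\begin{equation}\label{eq:mix}
\Big\|G\otimes G-\int M_{u,\theta}\otimes M_{u,\theta}\D\pi\Big\|_{L^1}\leq\eps_1:=C\eta^{1/3}.
\end{equation}

\medskip\noindent
{\bf Step \#2. The mixture is concentrated}. We identify densities with measures, and regard $\pi$ as a measure on Maxwellians $M$. Testing \eqref{eq:mix} on $S\times S$ and on $S\times\rr^d$ gives
\begin{equation}\label{eq:var}
\int\big(M(S)-G(S)\big)^2\D\pi(M)\leq3\eps_1\qquad\text{for every Borel set }S\subset\rr^d .
\end{equation}
Let $\Phi$ be the standard normal distribution function. Since $G$ is a density, there are half-spaces $S_i^\pm=\{v:\ v\cdot\mathsf e_i\leq r_i^\pm\}$ with $G(S_i^\pm)=\Phi(\pm1)$, where $\mathsf e_1,\dots,\mathsf e_d$ are the coordinate vectors. Set
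\[
\Xi(M):=\max_{i,\pm}|M(S_i^\pm)-\Phi(\pm1)| .
\]
By \eqref{eq:var}, $\int\Xi\D\pi\leq C\sqrt{\eps_1}$. If $\Xi=\Xi(M_{u,\theta})$ is small, then $(r_i^\pm-u_i)/\sqrt\theta=\pm1+O(\Xi)$, that is,
\[
\frac{r_i^+-r_i^-}{2\sqrt\theta}=1+O(\Xi),\qquad\frac1{\sqrt\theta}\Big(\frac{r_i^++r_i^-}2-u_i\Big)=O(\Xi).
\]
With \eqref{eq:gauss}, this shows that any two Maxwellians satisfy
\[
\|M-M'\|_{L^1}\leq C\big(\Xi(M)+\Xi(M')\big);
\]
the bound is trivial if either value of $\Xi$ is not small. Choose $M'$ with $\Xi(M')\leq C\sqrt{\eps_1}$. By \eqref{eq:mix},
\[
\|G-M'\|_{L^1}\leq\eps_1+\int\|M-M'\|_{L^1}\D\pi(M)\leq C\eta^{1/6}.
\]
This completes the proof for a single gas. In general, we have found $u_\al,\theta_\al$ such that
\[
\|G_\al-M_{u_\al,\theta_\al/m_\al}\|_{L^1}\leq\eps:=C\eta^{1/6},\qquad\al\in\cI .
\]

\medskip\noindent
{\bf Step \#3. Alignment of the parameters}. Fix an edge $\al\neq\bet$, and give $(U,z)$ the Gaussian law induced by the product of the two Maxwellians. This law changes by $O(\eps)$ in $L^1$ under $z\mapsto-z$. Hence an event which this map exchanges with its complement, up to a null set, has probability $\frac12+O(\eps)$.

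The events $\{z_i>0\}$ give $|\mathbb Ez_i|\leq C\eps\sqrt{\operatorname{Var}z_i}$, that is,
\begin{equation}\label{eq:uu}
|u_\al-u_\bet|\leq C\eps\sqrt{\theta_\al+\theta_\bet}.
\end{equation}
Next consider the event $\{(U_1-\mathbb EU_1)\,z_1>0\}$. By the bound just obtained, centering $z_1$ changes its probability by $O(\eps)$. After centering, the probability equals $\frac12+\frac1\pi\arcsin\varrho$, where $\varrho$ is the correlation coefficient of $U_1$ and $z_1$. So $|\varrho|\leq C\eps$. On the other hand,
\[
\operatorname{Cov}(U_1,z_1)=\frac{\theta_\al-\theta_\bet}{m_\al+m_\bet},\qquad\operatorname{Var}U_1+\operatorname{Var}z_1\leq C(\theta_\al+\theta_\bet).
\]
It follows that $|\log\theta_\al-\log\theta_\bet|\leq C\eps$ on every edge. By \eqref{eq:Poin} the same holds for all pairs. The temperatures are therefore comparable, and \eqref{eq:Poin} extends \eqref{eq:uu} to all pairs as well. Take $(u,\theta)$ from any one species and conclude by \eqref{eq:gauss}.
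\end{proof}

The entropy production controls the defect only through the weight $|z|^\gamma$, which degenerates at small or large relative velocities. The next proposition removes the weight, provided some of the mass is spread out.

\begin{pro}[{\bf Small entropy production}]\label{pro:local}
Let $\Lambda\geq1$ and $\zeta>0$. Suppose that $F_\al\geq0$ satisfy
\[
\int(1+|v|^2)F_\al\D v\leq\Lambda,\qquad\int\min\{F_\al,K_1\}\D v\geq c_1,\qquad\cD(F)\leq\zeta .
\]
Put $\rho_\al=\int F_\al$ and $G_\al=F_\al/\rho_\al$. Then there exist $u$ and $\theta$ such that
\[
\|G_\al-M_{u,\theta/m_\al}\|_{L^1}\leq C\Lambda\,\zeta^{1/(6d+12)},\qquad\al\in\cI,
\]
where $C$ depends only on $K_1$, $c_1$ and the model.
\end{pro}

\begin{proof}
Note that $c_1\leq\rho_\al\leq\Lambda$. Fix $r_0\leq1$ so small that a ball of radius $2r_0$ has volume at most $c_1/(2K_1)$. Then
\begin{equation}\label{eq:spread}
G_\al\big(\{|v-v_0|\geq2r_0\}\big)\geq\frac{c_1}{2\Lambda}\qquad\text{for all }v_0\in\rr^d,\ \al\in\cI .
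\end{equation}
Fix an edge $\al\bet$, and put $b=b_{\al\bet}$ and $P=G_\al\otimes G_\bet$. On the sphere we have the Poincar\'e inequality
\[
\iint b(\omega\cdot\sigma)|\psi(\omega)-\psi(\sigma)|^2\D\omega\D\sigma\geq c\int|\psi-\overline\psi|^2\D\omega ,
\]
where $\overline\psi$ is the mean of $\psi$. Indeed, by the Funk--Hecke formula the form on the left acts on spherical harmonics of degree $\ell$ as multiplication by $2\int b\,(1-p_\ell)\D\sigma$. Here $p_\ell$ is the zonal harmonic with $p_\ell(1)=1$. These numbers are positive for $\ell\geq1$, and they tend to $2a_{\al\bet}>0$.

Apply this inequality to $\psi(\omega)=\sqrt{P(U,|z|\omega)}$, and write $P_R(U,z)=P(U,Rz)$. By \eqref{eq:D},
\[
\iint|z|^\gamma\big|\sqrt{P_R}-\sqrt P\big|^2\D U\D z\leq C\zeta\qquad\text{for all }R\in O(d).
\]
Let $0<r\leq r_0$. On $\{r\leq|z|\leq1/r\}$ we have $|z|^\gamma\geq r^d$, while $P(|z|>1/r)\leq C\Lambda r^2$. The Cauchy--Schwarz inequality gives
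\begin{equation}\label{eq:outer}
\iint_{|z|\geq r}|P_R-P|\leq C\big(r^{-d/2}\sqrt\zeta+\Lambda r^2\big).
\end{equation}

It remains to bound $P(|z|<r)$. Fix $v_0$ and let $S=\{|v-v_0|<r,\ |z|\geq r_0\}$. By \eqref{eq:spread},
\[
P(S)\geq\frac{c_1}{2\Lambda}\,G_\al\big(\{|v-v_0|<r\}\big).
\]
Now let $R$ be uniformly distributed in $O(d)$. If $|z|\geq r_0$, the velocity $U+\frac{m_\bet}{m_\al+m_\bet}Rz$ is uniformly distributed on a sphere of radius at least $c$. It falls within distance $r$ of $v_0$ with probability at most $Cr^{d-1}\leq Cr$. So the average of $P_R(S)$ over $R$ is at most $Cr$, and \eqref{eq:outer} yields
\[
P(|z|<r)\leq\sup_{v_0}G_\al\big(\{|v-v_0|<r\}\big)\leq C\Lambda\big(r+r^{-d/2}\sqrt\zeta+\Lambda r^2\big).
\]
Together with \eqref{eq:outer}, this gives $\delta(\al,\bet)\leq C\Lambda^2(r+r^{-d/2}\sqrt\zeta)$. Choose $r=\zeta^{1/(d+2)}$; if this exceeds $r_0$, the proposition is trivial. Then $\delta(\al,\bet)\leq C\Lambda^2\zeta^{1/(d+2)}$ on every edge, and theorem \ref{thm:stab} applies.
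\end{proof}

\section{Free streaming and mixing}\label{sec:stream}

In this section $f$ is a renormalized solution, and $J=[s,s+T]$ is a long interval of time on which little entropy is produced:
\begin{equation}\label{eq:quiet}
T\geq1,\qquad\int_JD(t)\D t\leq T^{-2}.
\end{equation}
For $K\geq1$, fix $\Gamma_K\in C^1$ with $0\leq\Gamma_K'\leq1$, such that $\Gamma_K(y)=y$ for $y\leq K$ and $\Gamma_K'(y)=0$ for $y\geq2K$. Define the truncation
\[
h^K_\al:=\Gamma_K(f_\al)\,\one_{|v|\leq K},\qquad0\leq h_\al^K\leq\min\{f_\al,2K\}.
\]
The first lemma says that the truncation is almost freely transported. It uses the square-root splitting of the collision integrand, familiar from hydrodynamic limits \cite{GSR04}.

\begin{lem}[{\bf Approximate free streaming}]\label{lem:stream}
Assume \eqref{eq:quiet}. For all $t,t'\in J$,
\[
\iint\big|h^K_\al(t,x,v)-h^K_\al(t',x-(t-t')v,v)\big|\D v\D x\leq CK^{(d+3)/2}\,T^{-1/2}.
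\]
\end{lem}

\begin{proof}
With $q_{\al\bet}$ as in \eqref{eq:D}, we have
\[
|f_\al'f_{\bet*}'-f_\al f_{\bet*}|\leq2q_{\al\bet}\sqrt{f_\al f_{\bet*}}+q_{\al\bet}^2 .
\]
On the support of $\Gamma_K'(f_\al)$ we have $f_\al\leq2K$. Moreover, $\int_{|v|\leq K}|v-v_*|^\gamma\D v\leq CK^{d+2}(1+|v_*|^2)$. Therefore \eqref{eq:renorm}, \eqref{eq:bounds} and the Cauchy--Schwarz inequality give
\[
\big\|(\partial_t+v\cdot\nabla_x)h_\al^K\big\|_{L^1_{x,v}}\leq CK^{(d+3)/2}\sqrt{D(t)}+D(t).
\]
Integrate along characteristics, and note that $\int_J\sqrt D\D t\leq T^{-1/2}$ by \eqref{eq:quiet}.
\end{proof}

Free streaming on the torus makes velocity averages independent of $x$. This is the $L^2$ averaging lemma of \cite{GLPS88}, applied over a long time.

\begin{lem}[{\bf Velocity averages are nearly constant}]\label{lem:mixing}
Assume \eqref{eq:quiet}. Let $\varphi$ be one of the functions $1,v_1,\dots,v_d,|v|^2$, and set
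\[
X^K_{\al,\varphi}(t,x):=\int\varphi\,h_\al^K(t,x,v)\D v-\iint\varphi\,h_\al^K(s,y,v)\D v\D y .
\]
Then
\[
\frac1T\int_J\int|X^K_{\al,\varphi}|\D x\D t\leq CK^{(d+7)/2}\,T^{-1/2}.
\]
\end{lem}

\begin{proof}
Put $g=\varphi\,h_\al^K(s)$, so that $\|g\|_{L^2}^2\leq CK^5$. By lemma \ref{lem:stream}, replacing $\varphi h^K_\al(s+\tau)$ by $g(x-\tau v,v)$ makes an error of the asserted size. For $k\neq0$, the $k$-th Fourier coefficient of $\int g(x-\tau v,v)\D v$ is
\[
\int_\rr e^{-2\pi i\tau|k|r}\,\psi_k(r)\D r,\qquad\psi_k(r):=\int_{v\cdot k=r|k|}\widehat g(k,v)\D S(v).
\]
By Plancherel's theorem in $\tau$ and the Cauchy--Schwarz inequality on each hyperplane, its squared norm in $L^2(\rr_\tau)$ is
\[
\frac1{|k|}\int|\psi_k|^2\D r\leq CK^{d-1}\int|\widehat g(k,v)|^2\D v .
\]
Summing over $k\neq0$, we find
\[
\frac1T\int_0^T\int\Big|\int g(x-\tau v,v)\D v-\iint g\,\Big|^2\D x\D\tau\leq\frac{CK^{d+4}}T ,
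\]
and the lemma follows.
\end{proof}

\section{Renormalized solutions must equilibrate}\label{sec:proof}

We now combine the last two sections. The entropy bound in \eqref{eq:bounds} enters through the estimate
\begin{equation}\label{eq:UI}
\iint_Sf_\al\leq|S|^{1/2}+\frac{2C_0}{\log(1/|S|)}\leq\frac C{\log(1/|S|)},\qquad S\subset\rt^d\times\rr^d,\quad0<|S|<1,
\end{equation}
which follows by splitting at the level $f_\al=|S|^{-1/2}$.

\begin{thm}[{\bf Little entropy production implies near-equilibrium}]\label{thm:window}\mbox{}\newline
There exist $\kappa=\kappa(d)>0$, a constant $C$ and a set $\scrE$ as in theorem \ref{thm:main} such that the following holds. If $J$ satisfies \eqref{eq:quiet}, then there is one equilibrium $\bM\in\scrE$ with
\[
\dist(f(t),\bM)\leq CT^{-\kappa}\qquad\text{for all }t\in J .
\]
\end{thm}

\begin{proof}
Since $\dist(f(t),\bM)\leq C$ for all $\bM\in\scrE$, we may assume that $T$ is large. Put
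\[
\Lambda=T^{\kappa_0},\qquad K=\Lambda^{d+1}.
\]
Call a quantity \emph{negligible} if it is bounded by $C\Lambda^aT^{-a'}$, with exponents $a,a'>0$ which depend on $d$ but not on $\kappa_0$. Only finitely many such quantities occur below. We fix $\kappa_0=\kappa_0(d)>0$ so small that each of them is at most $C\Lambda^{-2}$.

\medskip\noindent
{\bf Step \#1. A good time and a good set}. By \eqref{eq:bounds},
\[
\iint(f_\al-h_\al^{K_0})\leq\frac{C_0}{\log K_0}+\frac{C_0}{K_0^2}\qquad\text{for }K_0>1 .
\]
Fix $K_0$, depending only on $C_0$, so that $\iint h_\al^{K_0}(s)\geq1/(2C_0)$. Put $\omega=K^{(d+7)/2}T^{-1/2}$ and
\[
\Psi(t,x):=\sum_\al\int(1+|v|^2)f_\al\D v+T^3\cD(f(t,x,\cdot))+\frac1\omega\sum_\al\Big(|X^{K_0}_{\al,1}|+\sum_\varphi|X^K_{\al,\varphi}|\Big).
\]
By \eqref{eq:bounds}, \eqref{eq:quiet} and lemma \ref{lem:mixing}, the mean of $\Psi$ over $J\times\rt^d$ is at most $C$. Choose $t_*\in J$ with $\int\Psi(t_*,x)\D x\leq C$, and let
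\[
\Omega:=\{x:\ \Psi(t_*,x)\leq\Lambda\},\qquad|\rt^d\setminus\Omega|\leq C/\Lambda .
\]
On $\Omega$, the deviations $X^{K_0}_{\al,1}$ and $X^K_{\al,\varphi}$ at time $t_*$ are negligible. In particular, for $x\in\Omega$ the functions $F_\al=f_\al(t_*,x,\cdot)$ satisfy the hypotheses of proposition \ref{pro:local} with
\[
K_1=2K_0,\qquad c_1=1/(4C_0),\qquad\zeta=\Lambda T^{-3}.
\]

\medskip\noindent
{\bf Step \#2. Local Maxwellians}. By proposition \ref{pro:local}, for each $x\in\Omega$ there is an equilibrium $\bM^x$ such that $\|F_\al-\bM^x_\al\|_{L^1(\rr^d)}$ is negligible. Its parameters satisfy
\begin{equation}\label{eq:range}
c_1\leq\rho_\al\leq\Lambda,\qquad\theta\geq c/\Lambda,\qquad|u|^2+\theta\leq C\Lambda .
\end{equation}
To see the second bound, use \eqref{eq:spread} with $v_0=u$. It shows that $M_{u,\theta/m_\al}$ gives mass at least $c/\Lambda$ to $\{|v-u|\geq2r_0\}$, and Chebyshev's inequality applies. For the third bound, $\int|v|^2G_\al\leq C\Lambda$ shows that $M_{u,\theta/m_\al}$ gives mass at least $2/3$ to a ball $\{|v|^2\leq C\Lambda\}$. Such a ball must contain $u$, and its volume is at least $c\,\theta^{d/2}$.

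\medskip\noindent
{\bf Step \#3. One global Maxwellian}. By \eqref{eq:range}, $\bM_\al^x\leq C\Lambda^{1+d/2}\leq K$, so $\Gamma_K(\bM^x_\al)=\bM^x_\al$. Also, $\int_{|v|>K}(1+|v|^2)\bM_\al^x\D v$ is exponentially small in $\Lambda$, and hence at most $C/T$. Since $\Gamma_K$ is $1$-Lipschitz, the difference
\[
\int\varphi\,\bM_\al^x\D v-\int\varphi\,h_\al^K(t_*,x,v)\D v
\]
is negligible for $\varphi=1,v_i,|v|^2$. By step \#1, the mass, momentum and energy of $\bM^x_\al$ therefore differ by negligible amounts from constants independent of $x\in\Omega$.

In the range \eqref{eq:range}, these moments determine $\rho_\al$, $u$ and $\theta$ with a Lipschitz constant polynomial in $\Lambda$. By \eqref{eq:gauss}, $\|\bM_\al^x-\bM_\al^{x'}\|_{L^1(\rr^d)}$ is negligible for all $x,x'\in\Omega$. Fix $x_0\in\Omega$ and set $\bM=\bM^{x_0}$. We obtain
\begin{equation}\label{eq:onOmega}
\|f_\al(t_*)-\bM_\al\|_{L^1(\Omega\times\rr^d)}\leq C\Lambda^{-2}.
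\end{equation}

We check that the parameters of $\bM$ lie in a fixed compact set. We know that $\rho_\al\geq c_1$, and \eqref{eq:onOmega} with \eqref{eq:bounds} gives $\rho_\al\leq C$. Let $S$ be the ball centered at $u$ which carries half of the mass of $\bM_\al$. By \eqref{eq:onOmega}, $f_\al(t_*)$ has mass at least $c$ in $\Omega\times S$. Then \eqref{eq:UI} gives $|S|\geq c$, that is, $\theta\geq c$. Finally, by \eqref{eq:onOmega} and the energy bound, a fixed ball $\{|v|\leq C\}$ carries at least $2/3$ of the mass of $\bM_\al$. As in step \#2, this gives $|u|+\theta\leq C$. These bounds define $\scrE$.

\medskip\noindent
{\bf Step \#4. The remaining points and times}. For any $r\geq1$, splitting at $|v|=r$ gives
\[
\int_{\rt^d\setminus\Omega}\int\min\{|f_\al(t_*)-\bM_\al|,1\}\D v\D x\leq\frac{Cr^d}\Lambda+\frac C{r^2}.
\]
Take $r^{d+2}=\Lambda$. With \eqref{eq:onOmega}, we get $\dist(f(t_*),\bM)\leq C\Lambda^{-2/(d+2)}$.

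The functions $f_\al$ and $h_\al^K$ differ only where $f_\al>K$ or $|v|>K$. Hence $\dist(f(t),h^K(t))\leq C/K$ at all times. Free streaming preserves the metric $\dist$ and leaves $\bM$ fixed. By lemma \ref{lem:stream}, for every $t\in J$,
\[
\dist(f(t),\bM)\leq\dist(f(t_*),\bM)+\frac CK+CK^{(d+3)/2}T^{-1/2}\leq C\Lambda^{-2/(d+2)}.
\]
This is the assertion, with $\kappa=2\kappa_0/(d+2)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $\Delta=\int_t^\infty D$. If $\Delta>1$, then \eqref{eq:pointwise} is trivial. Otherwise, apply theorem \ref{thm:window} on $[t,t+T]$ with $T=\Delta^{-1/2}$, or with arbitrarily large $T$ if $\Delta=0$.

For \eqref{eq:poly}, take $T=(C/\eps)^{1/\kappa}$, where $C\geq1$ is the constant of theorem \ref{thm:window}. Then $\dist(f(s),\scrE)\leq\eps$ unless $\int_s^{s+T}D>T^{-2}$. By Fubini's theorem,
\[
\int_0^\infty\int_s^{s+T}D(t)\D t\D s\leq C_0T ,
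\]
so the exceptional times $s$ have measure at most $C_0T^3=C\eps^{-3/\kappa}$.

Next suppose that $\dist(f(t),\bM)\leq\eps'\leq1/2$ with $\bM\in\scrE$. The set $S_\al=\{|f_\al(t)-\bM_\al|>1\}$ has measure at most $\eps'$, and $\bM_\al\leq C$. By \eqref{eq:UI},
\[
\dist_1(f(t),\bM)\leq\eps'+\sum_\al\iint_{S_\al}(f_\al(t)+\bM_\al)\leq\frac C{\log(1/\eps')}.
\]
Thus \eqref{eq:log} follows from \eqref{eq:poly} applied with $\eps'=e^{-C/\eps}$.

Finally, take $\eps=2C/\log T$ in \eqref{eq:log}, for large $T$. The exceptional times have measure at most $\sqrt T$, and $\dist_1(f(t),\scrE)$ is bounded. This gives \eqref{eq:cesaro}.
\end{proof}

\section{Two examples}\label{sec:ex}

The following examples concern a single gas with $m=1$ and $a=\int b\D\sigma$. They show that two features of theorem \ref{thm:main} are unavoidable. Both use the known mechanism of slow relaxation through high-energy tails \cite{CL03,CCL09}.

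\begin{exm}[{\bf The temperature must be left free}]\label{ex:temp}
Let $\gamma=0$, and take the spatially homogeneous data
\[
f_0=\Big(1-\frac1n\Big)M_{0,1}+\frac1nM_{0,n}.
\]
The homogeneous solutions satisfy \eqref{eq:bounds} with $C_0$ independent of $n$. For probability densities, $Q(f)=Q^+(f,f)-af$, where the bilinear gain term has norm $a$ on $L^1$. Hence
\[
\|f(t)-M_{0,1}\|_{L^1}\leq\frac2n\,e^{at}.
\]
The equilibrium with the energy of $f_0$ is $M_{0,2-1/n}$. For large $n$, the solution stays at a fixed distance from it until time $(\log n)/(2a)$. So no bound like \eqref{eq:poly} or \eqref{eq:log} holds for that equilibrium.
\end{exm}

\begin{exm}[{\bf A power law is necessary}]\label{ex:soft}
Let $\gamma<0$, let $V$ be large, and take
\[
f_0=M_{0,1}+\frac{\one_S}{V^2|S|},\qquad S=\{V\leq|v|\leq2V\}.
\]
Again $C_0$ is independent of $V$. The solutions of \cite{DL89} satisfy
\[
f(t,x+tv,v)\geq f_0(x,v)\exp\Big\{-\int_0^t\nu(s,x+sv,v)\D s\Big\},\qquad\nu=a\int|v-v_*|^\gamma f_*\D v_* .
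\]
By the bound on the mass, the mean of $\nu(s,x+sv,v)$ over $\rt^d\times S$ is at most $CV^\gamma$. Jensen's inequality gives
\[
\iint_{\rt^d\times S}\min\{f(t),1\}\geq V^{-2}\exp\{-CtV^\gamma\}.
\]
The members of $\scrE$ have exponentially small mass in $S$. Therefore $\dist(f(t),\scrE)\geq cV^{-2}$ for $t\leq V^{|\gamma|}$, and the right side of \eqref{eq:poly} cannot be smaller than $c\,\eps^{-|\gamma|/2}$.
\end{exm}

\begin{thebibliography}{DJMZ2016}

\bibitem[Ark1992]{Ark92}
L.~Arkeryd.
\newblock On the strong $L^1$ trend to equilibrium for the Boltzmann equation.
\newblock {\em Stud. Appl. Math.}, 87:283--288, 1992.

\bibitem[BD2016]{BD16}
M.~Briant and E.~S. Daus.
\newblock The Boltzmann equation for a multi-species mixture close to global equilibrium.
\newblock {\em Arch. Ration. Mech. Anal.}, 222:1367--1443, 2016.

\bibitem[CC1992]{CC92}
E.~A. Carlen and M.~C. Carvalho.
\newblock Strict entropy production bounds and stability of the rate of convergence to equilibrium for the Boltzmann equation.
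\newblock {\em J. Stat. Phys.}, 67:575--608, 1992.

\bibitem[CCL2009]{CCL09}
E.~A. Carlen, M.~C. Carvalho, and X.~Lu.
\newblock On strong convergence to equilibrium for the Boltzmann equation with soft potentials.
\newblock {\em J. Stat. Phys.}, 135:681--736, 2009.

\bibitem[CL2003]{CL03}
E.~A. Carlen and X.~Lu.
\newblock Fast and slow convergence to equilibrium for Maxwellian molecules via Wild sums.
\newblock {\em J. Stat. Phys.}, 112:59--134, 2003.

\bibitem[DJMZ2016]{DJMZ16}
E.~S. Daus, A.~J\"ungel, C.~Mouhot, and N.~Zamponi.
\newblock Hypocoercivity for a linearized multispecies Boltzmann system.
\newblock {\em SIAM J. Math. Anal.}, 48:538--568, 2016.

\bibitem[Des1990]{Des90}
L.~Desvillettes.
\newblock Convergence to equilibrium in large time for Boltzmann and B.G.K. equations.
\newblock {\em Arch. Ration. Mech. Anal.}, 110:73--91, 1990.

\bibitem[DV2005]{DV05}
L.~Desvillettes and C.~Villani.
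\newblock On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation.
\newblock {\em Invent. Math.}, 159:245--316, 2005.

\bibitem[DF1987]{DF87}
P.~Diaconis and D.~Freedman.
\newblock A dozen de Finetti-style results in search of a theory.
\newblock {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 23:397--423, 1987.

\bibitem[DL1989]{DL89}
R.~J. DiPerna and P.-L. Lions.
\newblock On the Cauchy problem for Boltzmann equations: global existence and weak stability.
\newblock {\em Ann. of Math.}, 130:321--366, 1989.

\bibitem[DL1991]{DL91}
R.~J. DiPerna and P.-L. Lions.
\newblock Global solutions of Boltzmann's equation and the entropy inequality.
\newblock {\em Arch. Ration. Mech. Anal.}, 114:47--55, 1991.

\bibitem[GLPS1988]{GLPS88}
F.~Golse, P.-L. Lions, B.~Perthame, and R.~Sentis.
\newblock Regularity of the moments of the solution of a transport equation.
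\newblock {\em J. Funct. Anal.}, 76:110--125, 1988.

\bibitem[GSR2004]{GSR04}
F.~Golse and L.~Saint-Raymond.
\newblock The Navier--Stokes limit of the Boltzmann equation for bounded collision kernels.
\newblock {\em Invent. Math.}, 155:81--161, 2004.

\bibitem[GMM2017]{GMM17}
M.~P. Gualdani, S.~Mischler, and C.~Mouhot.
\newblock Factorization of non-symmetric operators and exponential $H$-theorem.
\newblock {\em M\'em. Soc. Math. Fr.}, 153, 2017.

\bibitem[HT2021]{HT21}
S.~He and E.~Tadmor.
\newblock A game of alignment: collective behavior of multi-species.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 38:1031--1053, 2021.

\bibitem[IS2022]{IS22}
C.~Imbert and L.~Silvestre.
\newblock Global regularity estimates for the Boltzmann equation without cut-off.
\newblock {\em J. Amer. Math. Soc.}, 35:625--703, 2022.

\bibitem[Kac1956]{Kac56}
M.~Kac.
\newblock Foundations of kinetic theory.
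\newblock In {\em Proc. Third Berkeley Symp. Math. Statist. Probab.}, vol.~III, 171--197, 1956.

\bibitem[Lee2026]{Lee26}
D.~Lee.
\newblock Constructive trend to equilibrium for low-regularity Boltzmann and BGK equations.
\newblock arXiv:2611.23902, 2026.

\bibitem[Lio1994]{Lio94}
P.-L. Lions.
\newblock Compactness in Boltzmann's equation via Fourier integral operators and applications. I, II.
\newblock {\em J. Math. Kyoto Univ.}, 34:391--427 and 429--461, 1994.

\bibitem[Low1971]{Low71}
F.~Lowenthal.
\newblock Uniform finite generation of the rotation group.
\newblock {\em Rocky Mountain J. Math.}, 1:575--586, 1971.

\bibitem[OAI2026]{OAI26}
OpenAI.
\newblock Nonuniqueness for the periodic hard-sphere Boltzmann equation.
\newblock Preprint, github.com/openai/math, 2026.

\bibitem[Vil2003]{Vil03}
C.~Villani.
\newblock Cercignani's conjecture is sometimes true and always almost true.
\newblock {\em Comm. Math. Phys.}, 234:455--490, 2003.

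\end{thebibliography}
\end{document}
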